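\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newlist{enuma}{enumerate}{1}
\setlist[enuma]{label={\normalfont(\alph*)}}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\Win}{\mathrm{Win}}
\newcommand{\All}{\mathrm{All}}
\newcommand{\Some}{\mathrm{Some}}
\newcommand{\Init}{\mathrm{Init}}
\newcommand{\Safe}{\mathrm{Safe}}
\newcommand{\Eval}{\mathrm{Eval}}
\newcommand{\Stuck}{\mathrm{Stuck}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Search}{\mathrm{Search}}
\newcommand{\sel}{\mathsf{sel}}
\newcommand{\atom}{\mathsf{at}}

\title[Separation for the Alternation Hierarchy]{Separation for the Alternation Hierarchy of Tree Languages is Undecidable}
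\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{infinite trees, tree algebras, alternation hierarchy, separation.}

\begin{document}

\begin{abstract}
We study the separation problem for the levels $\Sigma_n$, $\Pi_n$, and $\Delta_n$ of the alternation hierarchy of regular languages of infinite trees. Our main result is that, for $n\geq 3$, this problem is undecidable for each of the three classes. We also prove that, for $n\geq 3$, two disjoint languages in $\Pi_n$ need not have a separator in $\Delta_n$. This answers a question of Arnold, Michalewski, and Niwi\'nski.
\end{abstract}

\maketitle

\section{Introduction}

An algebraic language theory is usually judged by the subclasses of the regular languages it can characterise. For finite words, a very productive way to such characterisations leads through the \emph{separation problem:} given two regular languages, does the subclass contain a language that includes the first one and is disjoint from the second? Solutions to this problem typically compute a family of subsets of a finite monoid, so they take place in a power-set algebra~\cite{Hen88,PZ16}. For infinite trees the corresponding tools are quite recent. Regular languages have syntactic algebras~\cite{Blu20}, and power sets can be formed, although for non-linear trees only in a restricted way~\cite{Blu23}. (See~\cite{Blu26} for the present state of the theory.) The question is now which subclasses they can handle.

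The best-known subclasses in this setting are the levels $\Sigma_n$, $\Pi_n$, and $\Delta_n=\Sigma_n\cap\Pi_n$ of the \emph{alternation hierarchy.} They count the alternations of least and greatest fixed points in a formula of the $\mu$-calculus or, equivalently, the priorities of an alternating parity automaton. The hierarchy is strict~\cite{Arn99,Bra99}. Deciding the level of a given language is a long-standing problem with solutions in special cases, e.g., \cite{CKLV13,FMS16}. Separation by deterministic automata and by game automata is decidable~\cite{CS21}. As far as we know, decidability of separation was not settled for any level of the alternation hierarchy above the second.

There is also an older, structural question. Rabin~\cite{Rab70} proved that any two disjoint languages in $\Pi_2$, the B\"uchi languages, have a separator in $\Delta_2$. One says that $\Pi_2$ has the \emph{separation property.} Santocanale and Arnold~\cite{SA05} extended this theorem to all levels, under the assumption that both languages are given by \emph{non-deterministic} automata of the level in question. The separation property fails for $\Sigma_2$~\cite{HMN09} and for all higher classes $\Sigma_n$~\cite{AMN14}. Whether it holds for $\Pi_n$ with $n\geq 3$ was left open by Arnold, Michalewski, and Niwi\'nski~\cite{AMN14}.

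We answer both questions in the negative. For every $n\geq 3$,
\begin{itemize}
\item the class $\Pi_n$ does not have the separation property, and it is undecidable whether two disjoint languages in $\Pi_n$ have a separator in $\Delta_n$ (Theorem~\ref{thm:delta});
\item it is undecidable whether two regular languages have a separator in $\Sigma_n$, and the same holds for $\Pi_n$ (Theorem~\ref{thm:main}).
\end{itemize}
Thus no computation in a power-set algebra, or anywhere else, can solve separation for these classes. Our results do not settle the membership problem.

To prove that no separator exists, we have to find structure in the syntactic algebra of an unknown language. We do so by looking at pairs of subsets that behave like the two truth values under a family of infinitary Boolean operations. Such a pair can be enlarged only finitely often. When it cannot be enlarged any further, we obtain a context that rounds every other element to one of the truth values. (The argument is reminiscent of the use of minimal sets in tame congruence theory~\cite{HM88}.) Hence a separator has to take sides on trees about which the two given languages say nothing. We arrange that, for a separator of low level, these decisions form a regular invariant for the computation of a Turing machine.

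Section~\ref{sec:types} recalls the alternation hierarchy and the part of the syntactic algebra that we need. Section~\ref{sec:pairs} develops the method just described, and Section~\ref{sec:inv} presents the undecidable problem we start from. The core of the article is Section~\ref{sec:delta}, which treats the classes $\Delta_n$. Finally, Section~\ref{sec:onesided} reduces separation for $\Delta_n$ to separation for $\Sigma_n$ and for $\Pi_n$.

\section{Automata and types}\label{sec:types}

We consider finite and infinite trees over a finite ranked alphabet and we use term notation for them. An infinite play of a parity game satisfies the \emph{parity condition} if the least priority occurring infinitely often is even. We will freely use that parity games are determined and that automata are effectively equivalent to monadic second-order logic~\cite{Rab69,AN01}.

\begin{defi}
(a) A tree language belongs to $\Sigma_n$ if it is recognised by an alternating parity automaton with priorities in $\{1,\dots,n\}$. It belongs to $\Pi_n$ if it is recognised by one with priorities in $\{0,\dots,n-1\}$. We set $\Delta_n:=\Sigma_n\cap\Pi_n$.

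(b) Suppose that the transitions of an automaton may also contain positive tests of the form `the current subtree belongs to $Z_i$'. Then it defines a monotone \emph{operator} that maps a tuple $\bar Z$ of languages to a language. Operators are classified in the same way as languages.

(c) A language $S$ \emph{separates} $A_1$ from $A_0$ if $A_1\subseteq S$ and $S\cap A_0=\emptyset$.
\end{defi}

We denote by $W_n$ the set of those complete binary trees, with an owner and a priority in $\{0,\dots,n\}$ at each vertex, that describe a game won by the player who wants the parity condition to hold. The following facts are standard. For (a) and (b) see~\cite{AN01}; for (c) see~\cite{Arn99,Bra99}.

\begin{prop}\label{prop:facts}\leavevmode
\begin{enuma}
\item Complementation of languages and dualisation of operators exchange $\Sigma_n$ and $\Pi_n$. Both classes are contained in $\Sigma_{n+1}$ and in $\Pi_{n+1}$.
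\item The operators in $\Sigma_n$ are effectively closed under union, intersection, composition, and simultaneous least fixed points. The same holds for $\Pi_n$ with greatest fixed points.
\item $W_n\notin\Sigma_{n+1}$.
\end{enuma}
\end{prop}

\begin{rem}
Our alphabets will have letters of arity $1$, $2$, and $3$. All results carry over to labellings of the complete binary tree via the usual encoding, since the set of codes is in $\Pi_1$ and automata can be translated in both directions without changing their priorities.
\end{rem}

Of the syntactic algebra of a language~\cite{Blu20} we only need the elements without variables. It is important that our contexts are non-linear.

\begin{defi}
(a) A \emph{context} is a tree $d$ in which any number of leaves, possibly none or infinitely many, are labelled by a variable $x$. We write $d(t)$ for the result of replacing all of them by $t$.

(b) The \emph{quotients} of a language $S$ are the sets $d^{-1}S:=\{\,t\mid d(t)\in S\,\}$. Two trees have the same \emph{type} if they belong to the same quotients.

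(c) A \emph{decoration} is a map between trees that replaces each letter $a$ by a letter whose arguments are those of $a$ together with some additional trees. The new letter and the additional trees depend only on $a$.
\end{defi}

\begin{lem}\label{lem:types}
Let $\calC$ be one of $\Sigma_n,\Pi_n,\Delta_n$, and let $S\in\calC$.
\begin{enuma}
\item Every quotient of $S$ belongs to $\calC$.
\item There are finitely many types, each a finite Boolean combination of quotients.
\item If the subtrees at an antichain of vertices are replaced by trees of the same respective types, the type of the whole tree does not change.
\item The preimage of $S$ under a decoration belongs to $\calC$.
\end{enuma}
\end{lem}
\begin{proof}
We may assume that $\calC$ is $\Sigma_n$ or $\Pi_n$. Fix an automaton for $S$ and let $Q(t)$ be the set of states from which it accepts $t$. When a play of the acceptance game enters a subtree $t$ in state $q$, the automaton can win the rest of the game precisely if $q\in Q(t)$. Hence the acceptance of a tree depends only, and monotonically, on the sets $Q(t)$ of the subtrees at a given antichain and on the part outside of these subtrees.

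It follows that $d^{-1}S$ is a positive Boolean combination of the languages $\{\,t\mid q\in Q(t)\,\}$. This proves (a) and (b). For (c), we first replace every old and every new subtree by a fixed representative with the same set $Q$. Then only finitely many different trees are involved, and we can perform the replacement in finitely many rounds. Each round replaces some occurrences of one tree by one other tree of the same type, which preserves the type by definition. For (d), we replace each move of the automaton into an additional tree by \emph{true} or \emph{false.}
\end{proof}

We regard finite and infinite words as trees with unary letters. By (b) and (d), when a word is turned into a tree by a decoration, the words leading to a given type form a regular language.

\section{Closed pairs}\label{sec:pairs}

Both of our constructions produce languages that are closed under certain Boolean operations of infinite arity. In this section we determine what such a closure property says about an arbitrary regular separator.

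\begin{defi}
(a) A \emph{gate} is a tree $s$ some of whose leaves are \emph{inputs,} together with a function $[s]$ that maps assignments $\nu$ of bits to the inputs to $\{0,1\}$. Given a tree $t_i$ for each input $i$, we write $s(\bar t)$ for the result of substituting them.

(b) Let $Z_0,Z_1$ be disjoint sets and let $\bar z$ be a family with one element $z_i$ for each input. We say that $\bar z$ \emph{forces} $s$ to $b$ with respect to $(Z_0,Z_1)$ if $[s](\nu)=b$ holds for every assignment $\nu$ such that $z_i\in Z_c$ implies $\nu_i=c$.

(c) A \emph{comb} is a gate that consists of an infinite branch with one input attached to each vertex. All of these vertices carry the same letter and have the same further subtrees. We allow one additional unary letter at the top.

(d) A \emph{Boolean system} consists of a set $\calG$ of gates, a language $U$, and disjoint non-empty languages $A_0,A_1\subseteq U$ with the following properties.
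\begin{itemize}
\item $\calG$ contains a comb computing the conjunction of its inputs, and one computing their disjunction.
\item For $s\in\calG$ and $\bar t$ in $U$, we have $s(\bar t)\in U$. If $\bar t$ forces $s$ to $b$ with respect to $(A_0,A_1)$, then $s(\bar t)\in A_b$.
\end{itemize}
\end{defi}

For the rest of this section we fix a Boolean system and a regular language $S$ separating $A_1$ from $A_0$. Let $H$ be the set of its types, and let $H_U$, $H_0$, and $H_1$ be the sets of types of the trees in $U$, $A_0$, and $A_1$, respectively. Note that $H_0\cap H_1=\emptyset$. By Lemma~\ref{lem:types}\,(c), contexts act on $H$ and gates act on $H_U$.

\begin{defi}
(a) A \emph{closed pair} consists of disjoint sets $X_0,X_1$ with $H_b\subseteq X_b\subseteq H_U$ such that $s(\bar\alpha)\in X_b$ whenever $s\in\calG$ and $\bar\alpha$ is a family in $H_U$ that forces $s$ to $b$ with respect to $(X_0,X_1)$.

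(b) The \emph{polynomials} form the least set of functions $H_U\to H_U$ that contains the identity and the constants, and that contains $\alpha\mapsto s\bigl((p_i(\alpha))_i\bigr)$ whenever $s\in\calG$ and all $p_i$ are polynomials.

(c) A closed pair is \emph{complete} if there is a polynomial $r$ with
\[
r[X_1]\subseteq X_1 \quad\text{and}\quad r[H_U\setminus X_1]\subseteq X_0\,.
\]

(d) A \emph{congruence} is an equivalence relation on $H_U$ that is preserved by all polynomials.
\end{defi}

\begin{rem}
(a) The pair $(H_0,H_1)$ is closed. To see this, represent each type in $H_c$ by a tree from $A_c$ and each remaining type by a tree from $U$.

(b) Polynomials are closed under composition, and each of them is induced by a context. We use the same letter for a polynomial and for a context inducing it.

(c) Changing the inputs of a gate to congruent ones gives a congruent result. As there are only finitely many pairs of types, we can make the change one pair at a time.

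(d) A gate with labels $X_0$, $X_1$, and $H_U$ at its inputs can be regarded as a non-linear tree with three variables. The closure condition lets us choose a separate element for every \emph{occurrence} of a variable. This is the outside-in semantics used for the power-set construction in Sections 4 and 5 of~\cite{Blu23}.
\end{rem}

Our first observation is that all differences within a side of a closed pair can be erased.

\begin{lem}\label{lem:normal}
For every closed pair, there are types $\alpha_0\in X_0$, $\alpha_1\in X_1$ and a polynomial $q$ with $q[X_0]=\{\alpha_0\}$ and $q[X_1]=\{\alpha_1\}$.
\end{lem}
\begin{proof}
Let $s_0$ be the comb for disjunction and $s_1$ the one for conjunction. Fix $b\in\{0,1\}$. By Lemma~\ref{lem:types}, the words $w\in X_b^\omega$ for which $s_b(w)$ is a given type form a regular language. Hence there is a surjective morphism $\varphi\colon X_b^+\to M$ to a finite semigroup such that $s_b(v^\omega)$ depends only on $\varphi(v)$ (see~\cite{PP04}). Choose $u\in X_b^+$ such that $e:=\varphi(u)$ is an idempotent in the minimal ideal of $M$, and set
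\[
q_b(\alpha):=s_b\bigl((u\alpha u)^\omega\bigr)\,.
\]
The set $eMe$ is a finite group with neutral element $e$. For $\alpha\in X_b$, some power of $\varphi(u\alpha u)$ is therefore equal to $e$. Hence $q_b(\alpha)=s_b(u^\omega)\in X_b$, and $q_b$ is constant on $X_b$. For $\alpha\in X_{1-b}$, the inputs force $s_b$ to $1-b$, so $q_b(\alpha)\in X_{1-b}$. We can take $q:=q_0\circ q_1$.
\end{proof}

To show that a pair is complete, we can treat the types one by one.

\begin{lem}\label{lem:complete}
Let $(X_0,X_1)$ be closed. Suppose that, for every $\rho\in H_U\setminus X_1$, there is a polynomial $p_\rho$ with $p_\rho[X_1]\subseteq X_1$ and $p_\rho(\rho)\in X_0$. Then the pair is complete.
\end{lem}
\begin{proof}
Apply the comb for conjunction to a sequence enumerating the polynomials $p_\rho$, with repetitions.
\end{proof}

For monotone gates, complete pairs exist in every quotient that keeps $H_0$ and $H_1$ apart.

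\begin{lem}\label{lem:monotone}
Suppose that $[s]$ is monotone for every $s\in\calG$. Let $\theta$ be a congruence that relates no element of $H_0$ to one of $H_1$. Then there is a complete closed pair whose sides are unions of $\theta$-classes.
\end{lem}
\begin{proof}
The $\theta$-saturations of $H_0$ and $H_1$ form a closed pair. Among all closed pairs with saturated sides, choose one, $(X_0,X_1)$, that is maximal with respect to inclusion. Fix $\rho\in H_U\setminus X_1$ and let $Y$ be the set of all types congruent to $p(\rho)$, for some polynomial $p$ with $p[X_1]\subseteq X_1$. Then $X_1\cup\{\rho\}\subseteq Y$. Since $X_0$ is saturated, it suffices by Lemma~\ref{lem:complete} to show that $Y$ meets $X_0$.

Suppose otherwise. We claim that $(X_0,Y)$ is closed, contrary to maximality. If $\bar\alpha$ forces $s$ to $0$ with respect to $(X_0,Y)$, then monotonicity implies that it also does so with respect to $(X_0,X_1)$. Hence $s(\bar\alpha)\in X_0$. Suppose that $\bar\alpha$ forces $s$ to $1$. For $\alpha_i\in Y$, choose a polynomial $p_i$ such that $p_i[X_1]\subseteq X_1$ and $p_i(\rho)\mathrel\theta\alpha_i$. For the other inputs, let $p_i$ be constant with value $\alpha_i$. The polynomial $p:=s((p_i)_i)$ maps $X_1$ into $X_1$, as $(X_0,X_1)$ is closed. Furthermore, $p(\rho)\mathrel\theta s(\bar\alpha)$. Thus $s(\bar\alpha)\in Y$.
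\end{proof}

\section{Regular invariants}\label{sec:inv}

The source of undecidability will be the following problem about finite words.

\begin{defi}
An \emph{instance} consists of two disjoint regular languages $P_0,P_1\subseteq\{0,1\}^*$ and a reflexive relation $R$ between binary words of equal length that is regular when read as a language over $\{0,1\}^2$. A \emph{solution} is a regular language $K$ with $P_1\subseteq K$ and $K\cap P_0=\emptyset$ such that
\[
x\in K \iff y\in K\,,\quad\text{for all } (x,y)\in R\,.
\]
\end{defi}

\begin{exa}\label{exa:small}
The instance where $P_0=\{0\}$, $P_1=\{1\}$, and $R$ consists of the identity and the pair $(1,0)$ has no solution.
\end{exa}

The next proof follows the use of reversible machines in~\cite{BFM23}. Recall that a deterministic Turing machine is \emph{reversible} if every configuration has at most one predecessor. Halting on the empty tape is undecidable for reversible one-tape machines~\cite{Lec63,Ben73}.

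\begin{lem}\label{lem:inv}
From a reversible machine one can compute an instance that has a solution if, and only if, the machine halts on the empty tape.
\end{lem}
\begin{proof}
We may use a larger alphabet, since letters can be coded by binary blocks of equal length. We write configurations as words, padded with any number of blanks. Let $\diamond$ and $\bullet$ be new letters. Let $R_0$ be the set of pairs
\[
\bigl(c\,{\diamond}^i{\bullet}\,{\diamond}^{j+1},\ c'\,{\diamond}^{i+1}{\bullet}\,{\diamond}^{j}\bigr)
\]
where $c'$ is the successor of $c$, padded to the same length. This is an injective partial function. Let $R$ be its reflexive closure. The set $P_1$ consists of the words $c\,{\bullet}\,{\diamond}^j$, and $P_0$ of the words $c\,{\diamond}^i{\bullet}\,{\diamond}^j$ with $i\geq1$, where in both cases $c$ is the initial configuration with arbitrary padding.

Suppose that the machine halts after $m$ steps. Then $K:=\bigcup_{k\leq m}R_0^k[P_1]$ is regular and closed under $R_0$. It is closed under $R_0^{-1}$ because $R_0$ is injective and the words in $P_1$ have no predecessor. It is disjoint from $P_0$ because a halting run does not return to the initial configuration. Hence $K$ is a solution.

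Suppose that the machine does not halt and that a solution $K$ is recognised by an automaton with $m$ states. Let $c$ be the configuration after $m$ steps, with enough padding to accommodate the run up to that point. The word $c\,{\diamond}^m{\bullet}$ is reachable from $P_1$, so it belongs to $K$. For $k\geq1$, the word $c\,{\diamond}^{m+k}{\bullet}$ is reachable from $P_0$, so it does not. This contradicts the Pumping Lemma.
\end{proof}

\section{The ambiguous classes}\label{sec:delta}

Fix $n\geq3$ and an instance $(R,P_0,P_1)$. We will construct two disjoint languages in $\Pi_n$ that have a separator in $\Delta_n$ precisely if the instance has a solution.

\subsection{Layers and conditionals}

Our alphabet consists of binary \emph{game letters} $\langle b,p\rangle$, for $b\in\{0,1\}$ and $0\leq p\leq n-2$, unary letters $e_0,e_1,f$, and a ternary letter $c$.

\begin{defi}
(a) A \emph{layer} is a tree whose root is labelled by $e_a$, for some $a$. Its \emph{arguments} are the subtrees at the minimal non-root vertices that do not carry a game letter. A layer describes a game between the players $0$ and $1$ that starts at the successor of the root. A vertex labelled $\langle b,p\rangle$ has priority $p$, and player $b$ chooses one of its successors. A finite play ends in an argument. An infinite play is won by player $a$ if it satisfies the parity condition, and by player $1-a$ otherwise.

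Replacing the arguments by inputs we obtain a gate $s$. Its value $[s](\nu)$ is the winner of the game when a play ending in the input $i$ is won by player $\nu_i$. Let $\calG$ be the set of these gates.

(b) A \emph{conditional} is a tree of the form
\[
c\bigl(l_1,r_1,c\bigl(l_2,r_2,\dots c(l_m,r_m,f(z))\dots\bigr)\bigr)\,,\quad m\geq 0\,.
\]
Its \emph{arguments} are the trees $l_i$, $r_i$, and $z$. Given languages $Z_0$ and $Z_1$, we say that $\bar l$ \emph{spells} the word $x\in\{0,1\}^m$ if $l_i\in Z_{x_i}$ for all $i$, and similarly for $\bar r$.
\end{defi}

We use the following operators.
\begin{itemize}
\item $\All(Z)$ and $\Some(Z)$ consist of the layers where all arguments, respectively some argument, belong to $Z$.
\item $\Win_b(Z)$ consists of the layers where player $b$ has a strategy all of whose plays either end in an argument in $Z$, or are infinite and won by $b$.
\item $\Init_b(Z_0,Z_1)$ consists of the conditionals where $\bar l$ and $\bar r$ spell a common word from $P_b$.
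\item $\Safe(Z_0,Z_1)$ consists of the conditionals that satisfy one of the following clauses.
\begin{enumerate}[label=(S\arabic*),start=0]
\item $z\in Z_0$ and $\bar l$ spells some word.
\item $z\in Z_1$ and $\bar r$ spells some word.
\item $\bar l$ and $\bar r$ spell words $x$ and $y$ with $(x,y)\in R$.
\end{enumerate}
\end{itemize}
The operator $\All$ is in $\Pi_1$ and $\Some$ is in $\Sigma_1$. Distinguishing the two possible root labels, we see that $\Win_b$ is a union of an operator in $\Pi_{n-1}$ and one in $\Sigma_{n-1}$. The last two operators are in $\Sigma_1$: the automaton guesses which language each argument belongs to and checks these guesses with a word automaton.

\begin{defi}
Let $(T_0,T_1)$ be the greatest solution of the equations
\[
T_b=\Win_b(T_b)\cup\Init_b(T_0,T_1)\,,\quad\text{for } b\in\{0,1\}\,,
\]
and let $U$ be the least solution of
\[
U=\All(U)\cup\Safe(T_0\cap U,\,T_1\cap U)\,.
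\]
We set $A_b:=T_b\cap U$.
\end{defi}

The intuition is that a conditional computes `if $z=0$ then $\kappa(x)$ else $\kappa(y)$', where $x$ and $y$ are spelled by $\bar l$ and $\bar r$. All that is specified about the function $\kappa$ is that it has value $b$ on $P_b$. The set $T_b$ contains trees whose value is $b$ in any case, while $U$ contains trees whose evaluation terminates. In case (S2), termination requires that $\kappa(x)=\kappa(y)$, so that $z$ need not be evaluated. This is the parallel conditional of Plotkin~\cite{Plo77}.

\begin{lem}\label{lem:system}\leavevmode
\begin{enuma}
\item $A_0$ and $A_1$ are disjoint languages in $\Pi_n$, and automata for them can be computed from the instance.
\item $(\calG,U,A_0,A_1)$ is a Boolean system with monotone gates.
\item $\Safe(A_0,A_1)\subseteq U$ and $\Init_b(A_0,A_1)\subseteq A_b$.
\end{enuma}
\end{lem}
\begin{proof}
(a) By Proposition~\ref{prop:facts}, $T_0$ and $T_1$ are in $\Pi_n$. The set $U$ is obtained from them by an operator in $\Sigma_2\subseteq\Pi_n$. Hence $A_b\in\Pi_n$.

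Let $U^\lambda$ be the $\lambda$-th stage of the induction defining $U$. We show that $T_0\cap T_1\cap U^\lambda=\emptyset$. Only the successor step needs an argument. Suppose that $t\in T_0\cap T_1\cap U^{\lambda+1}$. If $t$ is a layer, we let the two strategies play against each other. The play cannot be infinite, so it ends in an argument in $T_0\cap T_1\cap U^\lambda$. If $t$ is a conditional, one of the tuples $\bar l,\bar r$ lies in $U^\lambda$. By inductive hypothesis, this tuple spells at most one word with respect to $(T_0,T_1)$. This word would have to be in $P_0\cap P_1$. Both cases are impossible.

(b) The gates are clearly monotone. The comb with $e_b$ at the top and $\langle 1-b,0\rangle$ along its branch computes the conjunction, for $b=1$, and the disjunction, for $b=0$. If $\bar t$ lies in $U$, no $t_i$ has a game letter at the root. Thus $s(\bar t)$ is a layer with arguments $\bar t$, and it belongs to $\All(U)\subseteq U$. If $\bar t$ forces $s$ to $b$, player $b$ wins even when all arguments outside of $A_b$ count as losses. Hence $s(\bar t)\in\Win_b(T_b)\subseteq T_b$. Gates without inputs show that $A_b\neq\emptyset$.

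(c) This follows from the fixed-point equations and the reflexivity of $R$.
\end{proof}

\subsection{Evaluation}

Given a solution, we can evaluate trees as indicated above. The point is that non-termination of this evaluation can be certified without exceeding the level $\Sigma_n$.

\begin{prop}\label{prop:upper}
If the instance has a solution, some language in $\Delta_n$ separates $A_1$ from $A_0$.
\end{prop}
\begin{proof}
Let $\kappa$ be the characteristic function of a solution. Let $\Eval_b(Z_0,Z_1)$ be the set of conditionals that satisfy one of the following clauses.
\begin{enumerate}[label=(E\arabic*),start=0]
\item $z\in Z_0$ and $\bar l$ spells a word $x$ with $\kappa(x)=b$.
\item $z\in Z_1$ and $\bar r$ spells a word $y$ with $\kappa(y)=b$.
\item $\bar l$ and $\bar r$ spell words $x$ and $y$ with $\kappa(x)=\kappa(y)=b$.
\end{enumerate}
As $\kappa$ is regular, this operator is in $\Sigma_1$. Hence the least solution $(V_0,V_1)$ of
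\[
V_b=\bigl[\All(V_0\cup V_1)\cap\Win_b(V_b)\bigr]\cup\Eval_b(V_0,V_1)
\]
consists of languages in $\Sigma_n$. Let $V_b^\lambda$ denote its stages.

We have $V_0^\lambda\cap V_1^\lambda=\emptyset$, by induction on $\lambda$. For layers, we again let two strategies play against each other. For conditionals, note that (E0) and (E1) exclude each other when $Z_0$ and $Z_1$ are disjoint, and that any other two clauses evaluate $\kappa$ on a common word. Also note that determinacy implies
\begin{equation}\label{eq:total}
\All(V_0\cup V_1)\subseteq V_0\cup V_1\,.
\end{equation}

Next we show, by induction on $\lambda$, that
\[
U^\lambda\subseteq V_0\cup V_1 \quad\text{and}\quad T_b\cap U^\lambda\subseteq V_b\,.
\]
For a layer in $U^{\lambda+1}$, the first claim follows from~\eqref{eq:total}. If the layer is in $T_b$, the strategy of player $b$ only reaches arguments in $T_b\cap U^\lambda\subseteq V_b$, so the layer is in $V_b$. A conditional in $U^{\lambda+1}$ satisfies one of (S0)--(S2) with respect to the sets $T_c\cap U^\lambda\subseteq V_c$. It then satisfies the corresponding clause (E0)--(E2), for some value $b'$. In the case of (S2) we use here that $\kappa$ is invariant under $R$. If the conditional is in $T_b$, the words spelled in this clause belong to $P_b$, since $T_0\cap T_1\cap U=\emptyset$. Hence $b'=b$.

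Thus $V_1$ separates $A_1$ from $A_0$. It remains to prove that its complement is in $\Sigma_n$. For this, it suffices to show that the complement $N$ of $V_0\cup V_1$ is in $\Sigma_n$.

Let $\Bad\in\Pi_1$ be the set of trees that are neither layers nor conditionals. Let $\Stuck(Z_*,Z_0,Z_1)$ be the set of conditionals where we can assign to each argument an index $i\in\{*,0,1\}$, with the argument belonging to $Z_i$, such that these indices satisfy none of the clauses (E0)--(E2), for either value of $b$. This operator is in $\Sigma_1$. Let $D$ be the greatest solution of
\[
D=\Bad\cup\Some(D)\cup\Stuck(D,V_0,V_1)\,.
\]
Then $D$ is obtained from $V_0$ and $V_1$ by an operator in $\Pi_2\subseteq\Sigma_n$. Hence $D\in\Sigma_n$.

We claim that $D=N$. By~\eqref{eq:total} and the equations for $V_b$, we have $N\subseteq\Bad\cup\Some(N)\cup\Stuck(N,V_0,V_1)$. Hence $N\subseteq D$. Conversely, we show by induction that $D$ is disjoint from $V^\lambda:=V_0^\lambda\cup V_1^\lambda$. A layer in $V^{\lambda+1}$ has all its arguments in $V^\lambda$, so it is not in $\Some(D)$. A conditional in $V^{\lambda+1}$ satisfies a clause using only arguments in $V^\lambda$. Each of these arguments belongs to exactly one of $D,V_0,V_1$, so every assignment of indices satisfies the same clause. Hence the conditional is not in $\Stuck(D,V_0,V_1)$.
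\end{proof}

\subsection{Guards}

For the converse, we fix a regular language $S$ separating $A_1$ from $A_0$, and we use the notation of Section~\ref{sec:pairs}. The reason why $S$ can be simple is that the layers of a tree in $U$ have to be evaluated only to a well-founded depth. If there is no solution, we can get around this restriction with a context that always looks terminating and still passes on the value of its argument.

\begin{defi}
A \emph{guard} for a closed pair $(X_0,X_1)$ is a context $g$ with
\[
g[H]\subseteq H_U\,,\quad g[X_0]\subseteq X_0\,,\quad g[X_1]\subseteq X_1\,.
\]
\end{defi}

\begin{lem}\label{lem:guard}
If the instance has no solution, some closed pair has a guard.
\end{lem}
\begin{proof}
We say that a context $g$ \emph{leads} from a pair $(Y_0,Y_1)$ to a pair $(X_0,X_1)$ if $g[H]\subseteq H_U$ and $g$ maps one of the sets $Y_0,Y_1$ into $X_0$ and the other one into $X_1$. We will show that, for every complete pair, there is a context leading to it from some complete pair. By Lemma~\ref{lem:monotone}, complete pairs exist. As there are only finitely many, we obtain by composition a context $g$ leading from some pair to itself. Then $g\circ g$ is a guard.

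Hence, let $(X_0,X_1)$ be complete and let $r$ be the corresponding polynomial. Applying Lemma~\ref{lem:normal} to $(H_0,H_1)$, we obtain a polynomial $q$ with $q[H_b]=\{\tau_b\}$ and $\tau_b\in H_b$. Fix trees $t_b\in A_b$ of type $\tau_b$. For a bit $a$ and words $x,y$ of equal length, consider the conditional with arguments
\[
z=t_a\,,\quad l_i=t_{x_i}\,,\quad r_i=t_{y_i}\,.
\]
We set $F(a,x,y):=1$ if its type is in $X_1$, and $F(a,x,y):=0$ otherwise.

We claim that one of the following statements is false.
\begin{enumerate}[label=(I\arabic*),start=0]
\item $F(0,x,y)$ does not depend on $y$.
\item $F(1,x,y)$ does not depend on $x$.
\item $F(0,x,y)=F(1,x,y)$, for all $(x,y)\in R$.
\end{enumerate}
Otherwise, set $K:=\{\,x\mid F(0,x,x)=1\,\}$. This language is regular by Lemma~\ref{lem:types}. It contains $P_1$ and avoids $P_0$ by Lemma~\ref{lem:system}\,(c). For $(x,y)\in R$, we have
\[
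F(0,x,x)=F(0,x,y)=F(1,x,y)=F(1,y,y)=F(0,y,y)\,,
\]
where the last step uses that $R$ is reflexive. So $K$ would be a solution.

Changing one bit at a time, we therefore find a conditional and one of its arguments such that exchanging $t_0$ and $t_1$ in this argument changes the value of $F$, while the remaining arguments alone satisfy one of (S0)--(S2). Let $h$ be the context that has the variable in place of this argument. By Lemma~\ref{lem:system}\,(c), we have $h[H]\subseteq H_U$. Let $\chi(\alpha)$ be the truth value of $h(\alpha)\in X_1$. Then $\chi(\tau_0)\neq\chi(\tau_1)$.

Define a congruence on $H_U$ by
\[
\alpha\mathrel\theta\beta \quad:\iff\quad \chi(p(\alpha))=\chi(p(\beta))\,,\text{ for all polynomials } p\,.
\]
The polynomial $q$ shows that $\theta$ relates no element of $H_0$ to one of $H_1$. Lemma~\ref{lem:monotone} provides a complete pair $(Y_0,Y_1)$ whose sides are unions of $\theta$-classes. By Lemma~\ref{lem:normal}, there is a polynomial $q'$ with $q'[Y_b]=\{\alpha_b\}$ and $\alpha_b\in Y_b$. The types $\alpha_0$ and $\alpha_1$ are not congruent, so $\chi(p(\alpha_0))\neq\chi(p(\alpha_1))$ for some polynomial $p$. The context $r\circ h\circ p\circ q'$ leads from $(Y_0,Y_1)$ to $(X_0,X_1)$.
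\end{proof}

With a guard we can diagonalise. The use of Banach's Fixed-Point Theorem goes back to Arnold~\cite{Arn99}, and the idea of merging the games for a language and for its complement is taken from~\cite{AMN14}.

\begin{lem}\label{lem:diagonal}
If some closed pair has a guard, then $S\notin\Delta_n$.
\end{lem}
\begin{proof}
Let $g$ be a guard for $(X_0,X_1)$ and suppose that $S\in\Delta_n$. Let $L_0$ be the set of trees whose type is in $X_1$, and let $L_1$ be its complement. By Lemma~\ref{lem:types}, both languages are in $\Delta_n$. Fix automata for them with priorities in $\{1,\dots,n\}$.

Given a tree $t$, let $G_b$ be the acceptance game of the automaton for $L_b$ on $t$, with player $b$ in the role of the automaton. As usual, we present $G_b$ as a complete binary tree whose vertices carry an owner and a priority in $\{1,\dots,n\}$, such that the label of a vertex at depth $k$ depends only on the vertices of $t$ of depth at most $k$. If $t\in L_w$, then player $w$ wins both $G_0$ and $G_1$.

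We play the two games in turn, switching whenever priority $1$ appears. For $b\in\{0,1\}$ and vertices $u_0$ of $G_0$ and $u_1$ of $G_1$, let $s_b(u_b)$ be the following gate. Its root is labelled $e_b$, and below the root comes the subtree of $G_b$ at $u_b$. We cut this subtree at the minimal vertices $v\neq u_b$ of priority $1$, which become the inputs. All other vertices keep their owner. The vertex $u_b$ gets priority $0$, and the remaining priorities are decreased by $2$. We define the trees $\Phi_b(u_0,u_1)$ corecursively by substituting, in $s_b(u_b)$, for every input $v$ the tree
\[
g\bigl(\Phi_{1-b}(u_0',u_1')\bigr)\,,\quad\text{where } u_b':=v \text{ and } u_{1-b}':=u_{1-b}\,.
\]
Let $\Phi(t)$ be the tree $\Phi_0(u_0,u_1)$ where $u_0$ and $u_1$ are the two roots.

We claim that $t\in L_w$ implies that the type of $\Phi(t)$ is in $X_w$. Fix winning strategies for player $w$ in $G_0$ and $G_1$. Consider the triples $(b,u_0,u_1)$ where $u_0$ and $u_1$ are reachable under these strategies. The \emph{successors} of such a triple are the triples $(1-b,u_0',u_1')$ as above where $v$ is reachable under the strategy as well. There is no infinite sequence of successors: it would produce a play of $G_w$ that follows the strategy and contains priority $1$ infinitely often.

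We can therefore show by well-founded induction that the type of $\Phi_b(u_0,u_1)$ is in $X_w$, for every such triple. All trees substituted into $s_b(u_b)$ have their type in $g[H]\subseteq H_U$. By inductive hypothesis, those at inputs reachable under the strategy have their type in $g[X_w]\subseteq X_w$. Every infinite play of $s_b(u_b)$ that follows the strategy is won by $w$, since it is a suffix of such a play of $G_b$. Hence these types force $s_b(u_b)$ to $w$. The claim follows, as the pair is closed.

The label of a vertex of $\Phi(t)$ at depth $k$ depends only on the vertices of $t$ of depth less than $k$. Thus $\Phi$ is a contraction of the complete metric space of all trees, and it has a fixed point $t$. If $t\in L_0$, its type is in both $X_1$ and $X_0$. If $t\in L_1$, its type is both outside and inside of $X_1$. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:delta}
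Let $n\geq3$.
\begin{enuma}
\item There are two disjoint languages in $\Pi_n$ that have no separator in $\Delta_n$.
\item It is undecidable whether two disjoint languages in $\Pi_n$ have a separator in $\Delta_n$.
\end{enuma}
\end{thm}
\begin{proof}
By Proposition~\ref{prop:upper} and Lemmas~\ref{lem:guard} and~\ref{lem:diagonal}, the languages $A_0$ and $A_1$ have a separator in $\Delta_n$ if, and only if, the instance has a solution. For (a), we take the instance from Example~\ref{exa:small}. For (b), we use Lemma~\ref{lem:inv}.
\end{proof}

\section{The one-sided classes}\label{sec:onesided}

The preceding proof uses an automaton for the separator and one for its complement. To treat $\Sigma_n$ and $\Pi_n$, we show that a separator can be made to contain both. Fix $n\geq3$ and two disjoint regular languages $A_0,A_1$ over an alphabet $\Gamma$. We will use trees over $\Gamma$ as inputs of Boolean circuits. These circuits are easy to evaluate once every input has a value, but it is hard to tell whether their value is independent of the inputs outside of $A_0\cup A_1$.

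We add to $\Gamma$ a unary letter $\atom$, binary letters $\vee_p$, and ternary letters $\sel_p$, for $0\leq p\leq n$. The index $p$ is the \emph{priority} of the letter.

\begin{defi}
(a) A \emph{search gate} is a tree $s$ built from the letters $\vee_p$ and $\sel_p$ whose inputs are exactly the first successors of the vertices labelled $\sel_p$. Given an assignment $\nu$, a \emph{$\nu$-path} is an infinite path from the root that, at each vertex $\sel_p$ with input $i$, continues to the second successor if $\nu_i=0$ and to the third one if $\nu_i=1$. We set $[s](\nu):=1$ if, and only if, some $\nu$-path satisfies the parity condition. Let $\calG^*$ be the set of search gates.

(b) An \emph{atom} is a tree $\atom(t)$ with $t$ over $\Gamma$. The set $U^*$ of \emph{circuits} is the least set that contains all atoms and is closed under search gates.

(c) Given a bit for each occurrence of an atom, the \emph{value} of a circuit is defined by induction. We call such a choice of bits \emph{admissible} if every atom $\atom(t)$ with $t\in A_c$ receives the bit $c$. Let $A_b^*$ be the set of circuits that have value $b$ for every admissible choice.
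\end{defi}

\begin{exa}
Let $\top$ and $\bot$ be the complete binary trees labelled by $\vee_0$ and by $\vee_1$, respectively. These are gates without inputs with values $1$ and $0$. The gate $\neg x:=\sel_0(x,\top,\bot)$ computes negation. The combs
\[
\sel_0\bigl(x_0,\bot,\sel_0(x_1,\bot,\dots)\bigr)
\quad\text{and}\quad
\sel_1\bigl(x_0,\sel_1(x_1,\dots,\top),\top\bigr)
\]
compute conjunction and disjunction.
\end{exa}

It follows that $(\calG^*,U^*,A_0^*,A_1^*)$ is a Boolean system. A tree is a circuit if it is locally well-formed and no branch passes infinitely often from a vertex $\sel_p$ to its first successor. Hence $U^*\in\Sigma_2$. The values of all subcircuits form the unique labelling that extends the bits at the atoms and is correct at every gate. Thus $A_0^*$ and $A_1^*$ are definable in monadic second-order logic, and we can compute automata for them.

\begin{lem}\label{lem:circuits-up}
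If some language in $\Delta_n$ separates $A_1$ from $A_0$, then some language in $\Delta_n$ separates $A_1^*$ from $A_0^*$.
\end{lem}
\begin{proof}
Let $B_1\in\Delta_n$ be a separator and $B_0$ its complement among the trees over $\Gamma$. Giving $\atom(t)$ the bit $c$ for $t\in B_c$ is an admissible choice. We show that the circuits with value $1$ under this choice form a language in $\Delta_n$.

Let $\Search_1(Z_0,Z_1)$ be the set of trees with an infinite path of the following kind. It starts at the root, only visits letters $\vee_p$ and $\sel_p$, and satisfies the parity condition. At a vertex $\sel_p(z,\cdot,\cdot)$, either it takes the second successor and $z\in Z_0$, or it takes the third one and $z\in Z_1$. A non-deterministic B\"uchi automaton can guess such a path and verify the parity condition, so this operator is in $\Pi_2$. Let $\Search_0(Z_0,Z_1)$ be the set of trees with root $\vee_p$ or $\sel_p$ that are not in $\Search_1(Z_1^{\mathrm c},Z_0^{\mathrm c})$, where ${}^{\mathrm c}$ denotes the complement. This operator is in $\Sigma_2$. The least solution of
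\[
V_b=\atom(B_b)\cup\Search_b(V_0,V_1)
\]
therefore consists of languages in $\Sigma_n$. By induction on circuits, a circuit is in $V_b$ if, and only if, its value is $b$. Since $U^*\in\Sigma_2\subseteq\Delta_n$, it follows that $U^*\cap V_1=U^*\setminus V_0$ is in $\Delta_n$.
\end{proof}

For the converse, we again need a complete pair. Lemma~\ref{lem:monotone} does not apply, since search gates are not monotone. Instead we use that a separator of low level cannot tell which gates are constant.

\begin{lem}\label{lem:circuits-complete}
If $S\in\Sigma_n\cup\Pi_n$ separates $A_1^*$ from $A_0^*$, every maximal closed pair of types of $S$ is complete.
\end{lem}
\begin{proof}
We write $H_U$ for the set of types of circuits. Let $(X_0,X_1)$ be maximal and fix $\rho\in H_U\setminus X_1$. Set
\[
Y_b:=\{\,p(\rho)\mid p \text{ a polynomial with } p[X_1]\subseteq X_b\,\}\,.
\]
Then $X_b\subseteq Y_b$ and $\rho\in Y_1$.

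We claim that $Y_0\cap Y_1\neq\emptyset$. Otherwise, suppose that $\bar\alpha$ forces $s$ to $b$ with respect to $(Y_0,Y_1)$. For $\alpha_i\in Y_c$, choose a polynomial $p_i$ with $p_i(\rho)=\alpha_i$ and $p_i[X_1]\subseteq X_c$. For the other inputs, let $p_i$ be constant with value $\alpha_i$. Then $p:=s((p_i)_i)$ maps $X_1$ into $X_b$. Hence $s(\bar\alpha)=p(\rho)\in Y_b$. So $(Y_0,Y_1)$ would be a closed pair, contrary to maximality.

Thus there are polynomials $u_0,u_1$ and a type $\sigma$ with
\[
u_0(\rho)=u_1(\rho)=\sigma \quad\text{and}\quad u_b[X_1]\subseteq X_b\,.
\]

Let $G$ be a game tree as in the definition of $W_n$. We turn it into a search gate $s_G$. A vertex of priority $p$ becomes $\vee_p$ if it belongs to the player who wants the parity condition to hold. Otherwise it becomes $\sel_p$, with a new input. The assignments $\nu$ correspond to the strategies of the opponent, and $[s_G](\nu)=0$ says that this strategy is winning. By determinacy,
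\[
G\in W_n \iff [s_G](\nu)=1\,,\text{ for all } \nu\,.
\]
Let $W$ be the set of all $G$ such that $s_G(\sigma,\sigma,\dots)\in X_1$. Since the pair is closed, we have $W_n\subseteq W$. On the other hand, $W$ is the preimage under a decoration of a Boolean combination of quotients of $S$. Hence $W\in\Sigma_{n+1}$, by Lemma~\ref{lem:types}, and Proposition~\ref{prop:facts}\,(c) implies that $W\neq W_n$.

Choose $G\in W\setminus W_n$ and an assignment $\nu$ with $[s_G](\nu)=0$. Consider the polynomial $p:=s_G\bigl((u_{\nu_i})_i\bigr)$. It satisfies
\[
p(\rho)=s_G(\sigma,\sigma,\dots)\in X_1 \quad\text{and}\quad p[X_1]\subseteq X_0\,.
\]
Hence $\neg p$ maps $\rho$ into $X_0$ and $X_1$ into $X_1$. The result follows by Lemma~\ref{lem:complete}.
\end{proof}

\begin{prop}\label{prop:reduction}
Let $\calC$ be one of $\Sigma_n,\Pi_n,\Delta_n$. Some language in $\calC$ separates $A_1^*$ from $A_0^*$ if, and only if, some language in $\Delta_n$ separates $A_1$ from $A_0$.
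\end{prop}
\begin{proof}
$(\Leftarrow)$ is Lemma~\ref{lem:circuits-up}.

$(\Rightarrow)$ Let $S\in\calC$ be a separator. By Lemma~\ref{lem:circuits-complete}, there is a complete pair $(X_0,X_1)$. Let $r$ be the corresponding polynomial, and let $q,\alpha_0,\alpha_1$ be as in Lemma~\ref{lem:normal}. For $b\in\{0,1\}$, let $B_b$ be the set of trees $t$ over $\Gamma$ such that the type of $r(\atom(t))$ is in $X_b$. The sets $B_0$ and $B_1$ are complements of each other. For $t\in A_b$ we have $\atom(t)\in A_b^*$, so $A_b\subseteq B_b$.

Since $\alpha_0\neq\alpha_1$, there are a context $d$ and a bit $c$ such that $d$ maps the trees of type $\alpha_c$ into $S$ and those of type $\alpha_{1-c}$ into its complement. As negation exchanges the two sides of a closed pair, we obtain
\begin{align*}
t\in B_c &\iff d\bigl(q\bigl(r(\atom(t))\bigr)\bigr)\in S\,,\\
t\in B_{1-c} &\iff d\bigl(q\bigl(\neg r(\atom(t))\bigr)\bigr)\in S\,.
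\end{align*}
Thus $B_0$ and $B_1$ are both quotients of $S$, restricted to the alphabet $\Gamma$. By Lemma~\ref{lem:types}\,(a), both belong to $\calC$. Consequently, $B_1\in\Delta_n$.
\end{proof}

Together with Theorem~\ref{thm:delta}, this gives our main result.

\begin{thm}\label{thm:main}
Let $n\geq3$ and let $\calC$ be one of $\Sigma_n,\Pi_n,\Delta_n$. It is undecidable whether two given disjoint regular tree languages can be separated by a language in $\calC$.
\end{thm}

\begin{rem}
One can check whether a given automaton defines a separator, and whether two given automata define complementary languages. So all three problems are recursively enumerable. As our reductions start from the halting problem, they are complete for this class. In particular, there is no computable bound on the size of a smallest separating automaton in $\calC$.
\end{rem}

\section{Conclusion}

We have shown in Theorem~\ref{thm:delta} that Rabin's Separation Theorem does not extend to any class $\Pi_n$ with $n\geq3$. In view of~\cite{AMN14}, neither $\Sigma_n$ nor $\Pi_n$ has the separation property on these levels. By Theorem~\ref{thm:main}, separation is undecidable for $\Sigma_n$, $\Pi_n$, and $\Delta_n$. Both proofs work with pairs of subsets of the syntactic algebra of a separator, and both rely on contexts with infinitely many occurrences of their variable.

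The main question left open is the membership problem. Our constructions depend on the trees that belong to neither of the two given languages, so they say nothing about separating a language from its complement. They do show that a decision procedure for membership, if there is one, cannot be a special case of one for separation.

It would also be interesting to apply closed pairs to other classes. The results of Section~\ref{sec:pairs} only use that the separator is regular, and the proof of Proposition~\ref{prop:reduction} uses little more than closure under quotients and the ability to evaluate circuits. Natural candidates are the levels of the quantifier alternation hierarchies of first-order logic and chain logic.

\begin{thebibliography}{CKLV13}

\bibitem[AMN14]{AMN14}
A.~Arnold, H.~Michalewski, and D.~Niwi\'nski.
On the separation question for tree languages.
\emph{Theory of Computing Systems}, 55:833--855, 2014.

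\bibitem[AN01]{AN01}
A.~Arnold and D.~Niwi\'nski.
\emph{Rudiments of $\mu$-Calculus}. North-Holland, 2001.

\bibitem[Arn99]{Arn99}
A.~Arnold.
The $\mu$-calculus alternation-depth hierarchy is strict on binary trees.
\emph{RAIRO Theoretical Informatics and Applications}, 33:329--339, 1999.

\bibitem[Ben73]{Ben73}
C.~H. Bennett.
Logical reversibility of computation.
\emph{IBM Journal of Research and Development}, 17:525--532, 1973.

\bibitem[BFM23]{BFM23}
P.~Barcel\'o, D.~Figueira, and R.~Morvan.
Separating automatic relations.
In \emph{Proc.\ MFCS}, 2023.

\bibitem[Blu20]{Blu20}
A.~Blumensath.
Regular tree algebras.
\emph{Logical Methods in Computer Science}, 16(1), 2020.

\bibitem[Blu23]{Blu23}
A.~Blumensath.
The power-set construction for tree algebras.
\emph{Logical Methods in Computer Science}, 19(4:9), 2023.

\bibitem[Blu26]{Blu26}
A.~Blumensath.
The expansion problem for infinite trees.
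\emph{Logical Methods in Computer Science}, 22(1:20), 2026.

\bibitem[Bra99]{Bra99}
J.~C. Bradfield.
Fixpoint alternation: arithmetic, transition systems, and the binary tree.
\emph{RAIRO Theoretical Informatics and Applications}, 33:341--356, 1999.

\bibitem[CKLV13]{CKLV13}
T.~Colcombet, D.~Kuperberg, C.~L\"oding, and M.~Vanden Boom.
Deciding the weak definability of B\"uchi definable tree languages.
In \emph{Proc.\ CSL}, 2013.

\bibitem[CS21]{CS21}
L.~Clemente and M.~Skrzypczak.
Deterministic and game separability for regular languages of infinite trees.
In \emph{Proc.\ ICALP}, 2021.

\bibitem[FMS16]{FMS16}
A.~Facchini, F.~Murlak, and M.~Skrzypczak.
Index problems for game automata.
\emph{ACM Transactions on Computational Logic}, 17(4), 2016.

\bibitem[Hen88]{Hen88}
K.~Henckell.
Pointlike sets: the finest aperiodic cover of a finite semigroup.
\emph{Journal of Pure and Applied Algebra}, 55:85--126, 1988.

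\bibitem[HM88]{HM88}
D.~Hobby and R.~McKenzie.
\emph{The Structure of Finite Algebras}. American Mathematical Society, 1988.

\bibitem[HMN09]{HMN09}
S.~Hummel, H.~Michalewski, and D.~Niwi\'nski.
On the Borel inseparability of game tree languages.
In \emph{Proc.\ STACS}, 2009.

\bibitem[Lec63]{Lec63}
Y.~Lecerf.
Machines de Turing r\'eversibles.
\emph{Comptes Rendus de l'Acad\'emie des Sciences}, 257:2597--2600, 1963.

\bibitem[Plo77]{Plo77}
G.~D. Plotkin.
LCF considered as a programming language.
\emph{Theoretical Computer Science}, 5:223--255, 1977.

\bibitem[PP04]{PP04}
D.~Perrin and J.-\'E. Pin.
\emph{Infinite Words}. Elsevier, 2004.

\bibitem[PZ16]{PZ16}
T.~Place and M.~Zeitoun.
Separating regular languages with first-order logic.
\emph{Logical Methods in Computer Science}, 12(1), 2016.

\bibitem[Rab69]{Rab69}
M.~O. Rabin.
Decidability of second-order theories and automata on infinite trees.
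\emph{Transactions of the American Mathematical Society}, 141:1--35, 1969.

\bibitem[Rab70]{Rab70}
M.~O. Rabin.
Weakly definable relations and special automata.
In \emph{Mathematical Logic and Foundations of Set Theory}, pages 1--23. North-Holland, 1970.

\bibitem[SA05]{SA05}
L.~Santocanale and A.~Arnold.
Ambiguous classes in $\mu$-calculi hierarchies.
\emph{Theoretical Computer Science}, 333:265--296, 2005.

\end{thebibliography}

\end{document}
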